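\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[margin=1.3in]{geometry}

\title{Critical values, root numbers, and asymptotics\\ over an arbitrary finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\Fqbar}{\overline{\F}_q}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\bs}{\mathbf{s}}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Frob}{Frob}
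\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator*{\E}{\mathbb{E}}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a random monic polynomial of degree $n$ over a fixed finite field
$\F_q$, and let $C_f$ be the polynomial whose roots are the critical values of
$f$. We determine the limiting distribution of $C_f$ among the invertible classes
to any fixed modulus as $n\to\infty$. We also prove that root numbers cancel when a
fixed $\ell$-adic representation is pulled back along $f$, under an explicit
condition at one place. For example, if an abelian variety over $\F_q(x)$ has odd
conductor exponent at a finite place, then half of its polynomial base changes have
root number $-1$. The results hold for every $q$, including $q=2$.
\end{abstract}

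\section{Introduction}

Fix a finite field $\F_q$ of characteristic $p$ and a nonconstant polynomial
$M\in\F_q[x]$. Let $Y_n$ be the variety of monic degree-$n$ polynomials $f(T)$ for
which the map $f\colon\A^1\to\A^1$ is unramified above every root of $M$. The
varieties $Y_n$ carry natural abelian covers, coming from the branch divisor of $f$
and from the discriminants of its fibers. Our aim is to find the distribution of
Frobenius in these covers when $q$ is fixed and $n\to\infty$.

When $M=x$, the variety $Y_n$ is the space $\Conf_n$ of squarefree polynomials.
Church, Ellenberg and Farb \cite{CEF} explained how statistics on $\Conf_n(\F_q)$,
among them the equidistribution of the discriminant between squares and nonsquares,
are governed by the stable twisted cohomology of $\Conf_n(\C)$. Their limit theorem
holds for every $q$ because the Betti numbers involved grow subexponentially, a
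property they call \emph{convergence}. For most other families only exponential
bounds are available. The Grothendieck--Lefschetz formula then gives asymptotics
only for large $q$, as in \cite{EVW,SS1,SS2}. In this paper we avoid the cohomology
of $Y_n$, and use only that of curves and surfaces. This lets us treat every $q$.

\para{Critical values}
Let $\cM_n$ be the set of monic degree-$n$ polynomials in $\F_q[T]$. For
$f\in\cM_n$ with $f'\neq0$, define
\[
C_f(x)=\prod_{f'(\alpha)=0}\big(x-f(\alpha)\big)\ \in\ \F_q[x],
\]
the zeros of $f'$ being taken with multiplicity. Put $C_f=0$ if $f'=0$. Then
$f\in Y_n(\F_q)$ exactly when $C_f$ is prime to $M$. If $q$ is even then $f'$ is a
square, and hence so is $C_f$. Our first theorem says that there is no other
constraint. We write $\mu$ for the M\"obius function of $\F_q[T]$.

\begin{maintheorem}[{\bf Equidistribution of critical values}]\label{th:crit}
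Let $q$ be any prime power, and let $M\in\F_q[x]$ be nonconstant, with distinct
monic irreducible factors $\pi_1,\ldots,\pi_r$. Then $q^{-n}|Y_n(\F_q)|$ tends to a
positive limit as $n\to\infty$. Moreover, for $f$ uniform in $Y_n(\F_q)$:
\begin{enumerate}[(i)]
\item If $q$ is odd, $C_f\bmod M$ becomes equidistributed in $(\F_q[x]/M)^\times$.
\item If $q$ is even, $\big(C_f\bmod M,\ \mu(\pi_1(f)),\ldots,\mu(\pi_r(f))\big)$
becomes equidistributed in $\Gamma\times\{\pm1\}^r$, where $\Gamma$ is the group of
squares in $(\F_q[x]/M)^\times$.
\end{enumerate}
\end{maintheorem}

The modulus $M$ need not be squarefree, so the covers in question may be wildly
ramified. The signs $\mu(\pi_i(f))$ are absent from (i) because for odd $q$ they
are determined by $C_f\bmod M$ and the leading term of $f'$.

\para{Root numbers}
Fix a prime $\ell\ne p$ and an isomorphism $\Ql\approx\C$. Let $\rho$ be a
continuous finite-dimensional $\Ql$-representation of the absolute Galois group of
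$\F_q(x)$, ramified at finitely many places. Write $a_\pi$ for its Artin conductor
exponent at a place $\pi$. The substitution $x=f(T)$ gives a representation
$\rho_f$ over $\F_q(T)$. If $\varepsilon$ is the constant in the functional
equation of its $L$-function, the \emph{root number} of $\rho_f$ is
$W(\rho_f)=\varepsilon/|\varepsilon|$.

\begin{maintheorem}[{\bf Cancellation of root numbers}]\label{th:root}
Let $q$ be any prime power. Suppose that there is a finite place $\pi$ of $\F_q(x)$
with the following property.
\begin{itemize}
\item If $q$ is odd: on the inertia group at $\pi$, the character $\det\rho$
differs from the $a_\pi$-th power of the quadratic character.
\item If $q$ is even: $a_\pi$ is odd, or $(\det\rho)^2$ is ramified at $\pi$.
\end{itemize}
Then
\[
\lim_{n\to\infty}q^{-n}\sum_{f\in\cM_n}W(\rho_f)=0.
\]
In particular, if an abelian variety over $\F_q(x)$ has odd conductor exponent at
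some finite place, then the root numbers of its base changes along $f\in\cM_n$
become equidistributed in $\{\pm1\}$.
\end{maintheorem}

Some hypothesis is needed, since a quadratic character always has root number $1$.
Table A lists some special cases of our results, all proved in
\S\ref{s:deduce}. Entry (2) is Chowla's conjecture for polynomials with constant
coefficients. Entry (3) applies, for instance, to the elliptic curves
$Y^2+XY=X^3+f^5+f^2+1$ over $\F_2(T)$.

\begin{center}
\begin{tabular}{rll}
&\underline{Statistic of $f\in\cM_n$}&\underline{Behavior as $n\to\infty$, for every $q$}\\[8pt]
(1)&the $q$-tuple $(\Disc(f+c))_{c\in\F_q}$,&equidistributed in $(\F_q^\times)^q$\\
&given that no entry is zero&\\[6pt]
(2)&$\mu(F(f))$, for $F\in\F_q[x]$&mean tends to $0$\\
&squarefree and nonconstant&\\[6pt]
(3)&root number of $E_f$, for $E/\F_q(x)$ an elliptic&equidistributed in $\{\pm1\}$\\
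&curve with a finite multiplicative place&
\end{tabular}\\[6pt]
Table A
\end{center}

\para{Earlier work}
Questions of this kind are well understood when $n$ is fixed and $q\to\infty$. See
Carmon--Rudnick \cite{CR}, Carmon \cite{Ca} and Entin \cite{En} for the M\"obius
function, and Katz \cite{K2} for pullback families. For fixed $q$, Sawin and
Shusterman \cite{SS1,SS2} proved (2) with a power saving, even for separable $F$
with coefficients in $\F_q[T]$, when $p$ is odd and $q>4e^2p^2(\deg F)^2$. This
excludes all prime fields, and they raise the question of characteristic $2$ in
\cite{SS1}. Recent work of Gou, Wang and Xu \cite{GWX} on related problems takes
$q>10^{200}$. Klurman, Mangerel and Ter\"av\"ainen \cite{KMT} treat two-point
correlations for every $q$, with an additional average over $n$. The link between
root numbers of elliptic curves and the M\"obius function is developed by Helfgott
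\cite{He} and Conrad--Conrad--Helfgott \cite{CCH}.

We take from \cite{SS1}, which builds on Conrad--Conrad--Gross \cite{CCG}, the idea
of grouping polynomials by their derivative. We also use the $q$-analogue of van
der Corput's method, as in Graham--Ringrose \cite{GR}, and the device of bounding a
short character sum by a high moment over all shifts, as in Burgess \cite{Bu}. The
main new steps are the mean value estimate of \S\ref{s:mean} and the way it is
applied in \S\ref{s:classes}.

\para{What is not proved}
One would like to know, for every $q$, the joint distribution of the full
factorization types of the $\pi_i(f)$. This would include the asymptotic count of
twin primes $f,f+1$. We fall short of that: our method sees only local systems of
rank one. We also obtain no power saving, and we do not allow $M$ to depend on $T$.

\para{Outline of paper}
The rest of the introduction sketches the argument. In Section~\ref{s:lines} we
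reduce both theorems to a single statement, Theorem~\ref{th:lines}.
Section~\ref{s:smooth} collects two standard estimates for character sums. We prove
Theorem~\ref{th:lines} for odd $q$ in Section~\ref{s:odd}, and for even $q$ in
Section~\ref{s:even}.

\subsection{Counting exceptional character sums}

The polynomials $f+s^p$ all have the same critical points. As $s$ varies, each of
our statistics is therefore a product of local factors, one for each prime $P$
dividing $f'$. For odd $q$ the factor at $P$ depends on $f+s^p$ modulo $P$. We are
left with a sum of length about $q^{n/p}$ to a modulus of norm about $q^n$. For
small $q$, no general bound for so short a sum is known.

We count instead how many such sums can be large. Forget that the modulus $B=f'$ is
the derivative of the shift $A=f$, and let $(A\bmod B,\,B)$ run over all of its
roughly $q^{2n}$ values. When $B$ has boundedly many prime factors, Deligne's
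theorem for a certain surface shows that at most $n^{O(1)}q^n$ pairs give a large
sum. This just fails to be useful, since there are only $q^n$ pairs $(f,f')$.

The small prime factors of $f'$ supply what is missing. Let $R$ be their product.
Restricting $s$ to multiples of some $t$ divisible by $R$ freezes the local factors
at $R$. This divides the bound by $q^{\deg R}$, which matches the cost of requiring
$R\mid f'$. But a single $t$ of small degree can have more than any power of $n$
divisors $R$ of the same degree, and one application of the bound serves all of
them.

In characteristic $2$ the counting is easier, because $f'$ is a square and has at
most $n/2$ distinct roots. The work there lies in finding the local factors, since
a typical critical point is wildly ramified.

\section{Statistics along lines}\label{s:lines}

Write $\cO=\F_q[T]$ and $|R|=q^{\deg R}$. A \emph{prime} $P$ is a monic irreducible
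element of $\cO$, with valuation $v_P$. The Liouville function is
$\lambda(R)=\prod_P(-1)^{v_P(R)}$. The symbol $\E$ denotes an average, and $\Pr$
refers to the uniform distribution on $\cM_n$. Throughout, $n$ is large in terms of
all the parameters that are held fixed.

\subsection{Characters and lines}

\para{Characters}
Let $U=\A^1-\{M=0\}$. By a \emph{character on $U$} we mean a character $\chi$ of
finite order of $\pi_1(U)$, or the associated local system. We call $\chi$
\emph{ramified} if it is ramified at some root of $M$; the point $\infty$ is
ignored. For a finite extension $\kappa/\F_q$ and $\beta\in\kappa$, let
$\chi_\kappa(\beta)$ be the value of $\chi$ on the geometric Frobenius of the
$\kappa$-point $\beta$, or $0$ if $M(\beta)=0$. For $A\in\cO$ put
$\chi_P(A)=\chi_{\cO/P}(A\bmod P)$.

By class field theory, a Dirichlet character $\chi$ modulo $M$ gives a character on
$U$ with
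$\chi_\kappa(\beta)=\chi\big(\prod_{\sigma\in\Gal(\kappa/\F_q)}(x-\sigma\beta)\big)$.
It is ramified exactly when $\chi$ is nontrivial. For $f'\neq0$ we have
\begin{equation}\label{eq:Cf}
\chi(C_f)=\prod_{P\mid f'}\chi_P(f)^{v_P(f')}.
\end{equation}
If $q$ is odd and $F$ is a monic squarefree divisor of $M$, we write $\eta_F$ for
the character of the cover $y^2=F(x)$.

\para{Lines}
Fix positive integers $z$ and $k$. Let $S$ be the set of primes of degree at most
$z$, and put
\[
Q=\prod_{P\in S}P^k,\qquad
I=\{s\in\cO:\ Q\mid s,\ \deg s<n/p-k\}.
\]
The \emph{line} through $f\in\cM_n$ is the set $\{f+s^p:s\in I\}$. The lines
partition $\cM_n$, and the derivative is constant on each of them.

We call $f$ \emph{admissible} if $\deg f'\geq n-k$ and $v_P(f')<k$ for all
$P\in S$. This is a property of the line through $f$. We call $f$ \emph{clean} if
no prime outside $S$ divides both $f'$ and $M(f)$.

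\begin{lemma}\label{le:rare}
We have $\limsup_n\Pr(f\text{ is not clean})\ll q^{-z}\deg M$. For fixed $z$, the
quantity $\limsup_n\Pr(f\text{ is not admissible})$ tends to $0$ as $k\to\infty$.
\end{lemma}

\begin{proof}
The map $f\mapsto(f,f')$ is a bijection $\cO/P^2\to(\cO/P)^2$. So if
$\deg P\le n/2$, then $P$ divides both $f'$ and $M(f)$ with probability at most
$|P|^{-2}\deg M$. The sum over $P\notin S$ is $O(q^{-z}\deg M)$. To treat larger
primes, partition $\cM_n$ into the sets $\{f+s^p:\deg s<n/p\}$. If $f'\ne0$, at
most one prime $P$ of degree greater than $n/2$ divides $f'$. The elements of the
set are distinct modulo $P$, so at most $\deg M$ of them are roots of $M$ modulo
$P$. Finally, $\Pr(f'=0)\to0$.

The derivatives of the $T^i$ with $1\le i\le k$ and $p\nmid i$ are linearly
independent modulo $P^k$, so $\Pr(P^k\mid f')\le q^{-\lfloor k/2\rfloor}$. If
$\deg f'<n-k$, then at least $\lfloor(k-1)/2\rfloor$ specified coefficients of $f$
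vanish. The second claim follows.
\end{proof}

\begin{lemma}[{\bf Local rigidity}]\label{le:rigid}
Let $f$ be admissible, let $g$ lie on its line, and let $v\in S\cup\{\infty\}$. The
completion of $\F_q(T)$ at $v$ has a continuous $\F_q$-automorphism which is
trivial on the residue field and takes $f$ to $g$.
\end{lemma}

\begin{proof}
For $v\in S$ we have $v(f-g)\geq2k$ and $v(f')\le k-1$. By Hensel's lemma the
equation $f(\tau)=g(T)$ has a solution with $v(\tau-T)\geq2$, and $T\mapsto\tau$ is
the required automorphism. For $v=\infty$, the polynomial
$T^{-n}\big(f(T(1+X))-g(T)\big)$ in $X$ has integral coefficients. Its constant term
has valuation greater than $2k$, and its linear coefficient has valuation at most
$k-1$. It therefore has a root $\xi$ of positive valuation, and we take
$T\mapsto T(1+\xi)$.
\end{proof}

\begin{definition}
Let $\chi$ be a character on $U$, and let $F$ be a monic squarefree divisor of $M$.
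For $f'\neq0$ put
\[
\Xi(f)=\lambda(F(f))\prod_{P\mid f',\ P\notin S}\chi_P(f)^{v_P(f')}.
\]
Thus $|\Xi(f)|=1$ if $f$ is clean, and $\Xi(f)=0$ otherwise. For odd $q$, the pair
$(\chi,F)$ is \emph{nondegenerate} if $\chi\eta_F$ is ramified. For even $q$, it is
\emph{nondegenerate} if $F\neq1$ or $\chi^2$ is ramified.
\end{definition}

\begin{theorem}[{\bf Cancellation along most lines}]\label{th:lines}
If $(\chi,F)$ is nondegenerate, then for all $z$ and $k$,
\[
\limsup_{n\to\infty}\ q^{-n}\sum_{\substack{f\in\cM_n\\ \text{admissible}}}
\Big|\E_{s\in I}\Xi(f+s^p)\Big|\ \ll\ q^{-z},
\]
with an absolute implied constant.
\end{theorem}

\subsection{The product formula}

We recall the facts about local constants that we need. Let $V$ be an $\ell$-adic
representation over a completion $K_v$ of a global function field with constants
$\F_q$, and let $\omega$ be a nonzero differential of $K_v$. After fixing a
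nontrivial additive character of $\F_q$, one has a local root number $W(V,\omega)$
of absolute value $1$. It depends only on the isomorphism class of $(K_v,V,\omega)$
over $\F_q$, and it has the following properties.
\begin{enumerate}[(W1)]
\item The root number of a global representation $\rho$ is
$\prod_vW(\rho_v,\omega)$, for any nonzero rational differential $\omega$.
\item If $V$ is unramified, $W(V,\omega)$ is a positive multiple of
$\det(\Frob_v|V)^{v(\omega)}$.
\item If $v(\omega)=0$, and $V'$ is the restriction of $V$ to the unramified
extension of degree $\delta$, then
$W(V',\omega)=(-1)^{(\delta-1)a(V)}W(V,\omega)^\delta$, where $a(V)$ is the
conductor exponent.
\end{enumerate}
Here (W1) is Laumon's product formula \cite[Th\'eor\`eme 3.2.1.1]{La}. For the
local properties see \cite{D1} or \cite[\S\S3--4]{Ta}. Property (W3) follows from
inductivity in degree zero. Indeed, the representation induced from $V'$ is the sum
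of the twists of $V$ by the unramified characters $\Frob\mapsto\zeta$ with
$\zeta^\delta=1$, and such a twist multiplies $W(V,\omega)$ by $\zeta^{a(V)}$.

Now let $\rho$ be unramified on $U$. By \cite[1.3.4]{D2}, $\det\rho$ is the product
of a character $\chi$ on $U$ and a character of $\Gal(\Fqbar/\F_q)$. Let $F$ be the
product of the monic irreducible $\pi\mid M$ with $a_\pi$ odd, and form $\Xi$ from
$(\chi,F)$.

\begin{proposition}[{\bf Root numbers along a line}]\label{pr:rootline}
For each admissible $f$ there is a constant $c$ with $|c|=1$ such that
$W(\rho_g)=c\,\Xi(g)$ for every clean $g$ on the line through $f$.
\end{proposition}

\begin{proof}
Apply (W1) to $\rho_g$ with $\omega=dg=f'\,dT$, the pullback of $dx$. By
Lemma~\ref{le:rigid}, the factors at $S\cup\{\infty\}$ do not depend on $g$, and
neither do the valuations $v_P(\pi(g))$ for $P\in S$ and $\pi\mid M$.

Consider the primes $P\notin S$ not dividing $M(g)$. Since $g$ is clean, these
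include all $P\notin S$ dividing $f'$. By (W2) they contribute
$\prod_{P\mid f',\,P\notin S}\chi_P(g)^{v_P(f')}$, times a factor that depends only
on $f'$.

Finally, fix $\pi\mid M$ and consider the primes $P\notin S$ dividing $\pi(g)$. At
such a prime the map $g$ is unramified, of residue degree
$\delta_P=\deg P/\deg\pi$. By (W3) the local factor is
\[
(-1)^{a_\pi}\big((-1)^{a_\pi}W(\rho_\pi,dx)\big)^{\delta_P}.
\]
Each of these primes divides $\pi(g)$ exactly once, so $\sum\delta_P$ does not
depend on $g$. The product of these factors is therefore a constant times
$\lambda(\pi(g))^{a_\pi}$.
\end{proof}

\subsection{Deducing the main theorems}\label{s:deduce}

\begin{proof}[Proof of Theorem~\ref{th:root}]
Let $M$ be the product of the finite places where $\rho$ ramifies. The hypothesis
says exactly that the pair $(\chi,F)$ in Proposition~\ref{pr:rootline} is
nondegenerate. By that proposition, $|\E_fW(\rho_f)|$ is at most the average in
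Theorem~\ref{th:lines}, plus the probability that $f$ is not admissible or not
clean. Let $n\to\infty$, then $k\to\infty$, then $z\to\infty$, and use
Lemma~\ref{le:rare}.

For an abelian variety, $\det\rho$ is a power of the cyclotomic character and so is
unramified everywhere. The hypothesis then says that some $a_\pi$ is odd.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:crit}]
The polynomial $C_f$ is prime to $M$ exactly when no prime divides both $f'$ and
$M(f)$. By Lemma~\ref{le:rare} and the Chinese remainder theorem, the probability
of this tends to $\prod_P(1-r_P|P|^{-2})$, where $r_P\le\min(|P|,\deg M)$ is the
number of roots of $M$ in $\cO/P$. This product is positive. (This density is also
a case of the squarefree sieve; see \cite{Po}.)

Let $\chi$ be a Dirichlet character modulo $M$, suppose that $(\chi,F)$ is
nondegenerate, and let $w_n$ be any functions on $\cO$ bounded by $1$. By
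\eqref{eq:Cf}, $w_n(f')\chi(C_f)\lambda(F(f))$ is $\Xi(f)$ times a factor which is
bounded by $1$ and constant on lines. Taking limits as in the previous proof gives
\begin{equation}\label{eq:mean}
\lim_{n\to\infty}\ \E_{f\in\cM_n}w_n(f')\,\chi(C_f)\,\lambda(F(f))=0.
\end{equation}
Only $f\in Y_n(\F_q)$ contribute. For these $F(f)$ is squarefree, so
$\lambda(F(f))=\prod_{\pi_i\mid F}\mu(\pi_i(f))$. For odd $q$, every pair
$(\chi,1)$ with $\chi\neq1$ is nondegenerate. For even $q$, every nontrivial
character of $\Gamma\times\{\pm1\}^r$ comes from a nondegenerate pair. So
\eqref{eq:mean} proves (i) and (ii).
\end{proof}

Entry (3) of Table A holds because a multiplicative place has conductor exponent
$1$. For entry (2), take $F$ monic and apply \eqref{eq:mean} with $M=F$ and $\chi$
trivial. For entry (1), note that $\Disc(f+c)$ is $C_f(-c)$ times a nonzero
constant depending only on $n$ and $f'$. Apply \eqref{eq:mean} with $M=x^q-x$ and
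$F=1$. When $q$ is even, every nontrivial $\chi$ modulo this $M$ has odd order, so
$\chi^2\neq1$.

\section{Character sums to smooth moduli}\label{s:smooth}

Let $G$ be a finite abelian group. For $\varphi\colon G\to\C$ put
$\Delta_h\varphi(s)=\varphi(s+h)\overline{\varphi(s)}$. Given subgroups
$H_1,\ldots,H_m$ of $G$, define $\|\varphi\|_{H_1,\ldots,H_m}\geq0$ by
\[
\|\varphi\|_{H_1,\ldots,H_m}^{2^m}
=\E_{s\in G}\ \E_{h_i\in H_i}\Delta_{h_1}\cdots\Delta_{h_m}\varphi(s).
\]
If $\varphi$ factors through a quotient $G'$ onto which every $H_i$ surjects, this
is the Gowers norm $\|\varphi\|_{U^m(G')}$ of \cite{Go}.

\begin{lemma}[{\bf van der Corput}]\label{le:vdc}
Let $d\geq1$, and let $\varphi,w_1,\ldots,w_m$ be functions on $G$ bounded by $1$.
Suppose that $\Delta_{h_1}\cdots\Delta_{h_{d-1}}w_i$ is $H_i$-invariant whenever
$h_1,\ldots,h_{d-1}\in H_i$. Then $|\E_G\varphi\,w_1\cdots w_m|$ is at most the norm
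of $\varphi$ for the list in which each $H_i$ occurs $d$ times.
\end{lemma}

\begin{proof}
If $w$ is $H$-invariant and bounded by $1$, then for any $\Phi$ the
Cauchy--Schwarz inequality gives
\[
\Big|\E_G\Phi w\Big|^2\le\E_{s\in G}\Big|\E_{h\in H}\Phi(s+h)\Big|^2
=\E_{h\in H}\ \E_G\Delta_h\Phi.
\]
Apply this $d-1$ times with $H=H_1$ and $w=1$, and then once with
$w=\Delta_{h_1}\cdots\Delta_{h_{d-1}}w_1$, using convexity at each step. This
removes $w_1$ and replaces the other functions by $d$-fold differences, which still
satisfy the hypothesis. Repeat for $w_2,\ldots,w_m$.
\end{proof}

\begin{lemma}[{\bf Weil}]\label{le:weil}
Let $\kappa$ be a finite field, and let $Z\subset\A^1_\kappa$ be a closed set with
at most $D$ geometric points. For $\epsilon\in\{0,1\}^m$, let
$\varphi_\epsilon\colon\kappa\to\C$ be the Frobenius function of a finite-order
character on $\A^1_\kappa-Z$ whose Swan conductors are at most $D$, extended by zero
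on $Z$. Suppose that the character for $\epsilon=0$ is ramified at a point of $Z$.
Then
\[
\E_{y\in\kappa}\ \E_{h\in\kappa^m}\ \prod_\epsilon\varphi_\epsilon(y+\epsilon\cdot h)
\ \ll_{D,m}\ |\kappa|^{-1/2}.
\]
\end{lemma}

\begin{proof}
For all but a proportion $O(1/|\kappa|)$ of the $h$, no $\epsilon\cdot h$ with
$\epsilon\neq0$ is a difference of two points of $Z$. For such $h$ the product
comes from a character that is still ramified at a point of $Z$, and has bounded
conductor. Weil's Riemann hypothesis for curves bounds its average over $y$.
\end{proof}

\section{Odd characteristic}\label{s:odd}

In this section $q$ is odd. Theorem~\ref{th:lines} is then a consequence of the
following statement.

\begin{proposition}\label{pr:odd}
Let $\chi$ be a ramified character on $U$. Put
$X(f)=\prod_{P\mid f',\,P\notin S}\chi_P(f)^{v_P(f')}$, with $X(f)=0$ if $f'=0$, and
put $\Phi(f)=|\E_{s\in I}X(f+s^p)|$. Then $\E_{f\in\cM_n}\Phi(f)\to0$ as
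$n\to\infty$.
\end{proposition}

To see this, apply Proposition~\ref{pr:rootline} to $\rho=\eta_F$. If $F\neq1$ and
$g$ is admissible and clean, then $\rho_g$ is a geometrically nontrivial quadratic
character, so $W(\rho_g)=1$. Hence on an admissible line, and for clean $g$,
\[
\lambda(F(g))=\pm\prod_{P\mid f',\ P\notin S}\eta_{F,P}(g)^{v_P(f')}
\]
with a constant sign. This is the form of Pellet's formula used in \cite{SS1,SS2}.
So on such a line $\Xi$ is, up to sign, the function $X$ for the character
$\chi\eta_F$.

\subsection{A mean value over all shifts and all prime moduli}\label{s:mean}

Fix a ramified character $\chi$. In this subsection, constants depend only on $q$,
$M$ and $\chi$. Put
\[
m=10p,\qquad N=m\,2^{2m+1},\qquad J=\{s\in\cO:\deg s<n/(2p)\}.
\]
Call $t\in\cO$ a \emph{step} if $1\le\deg t\le n/(4p)$ and every prime factor of $t$
has degree at most $n/(5p)$.

\begin{proposition}[{\bf Mean value estimate}]\label{pr:mean}
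There is a constant $C$ such that for every step $t$ and all positive integers
$e_1,\ldots,e_j$ with sum $E\le n$,
\[
\sum_{\substack{P_1,\ldots,P_j\\ \deg P_i=e_i}}\ \
\sum_{\substack{A_1,\ldots,A_j\\ A_i\in\cO/P_i}}
\Big|\E_{s\in J}\ \prod_{i=1}^j\chi_{P_i}\big(A_i+(ts)^p\big)\Big|^{2N}
\ \ll\ n^{Cj}q^E.
\]
The primes $P_i$ are not required to be distinct.
\end{proposition}

For $\bs=(s_1,\ldots,s_{2N})\in J^{2N}$ put $w_\nu=(ts_\nu)^p$. Let $\chi^{(\nu)}$ be
$\chi$ for $\nu\le N$ and $\overline\chi$ for $\nu>N$, and define
\[
\Pi_e(\bs)=\sum_{\deg P=e}\ \sum_{A\in\cO/P}\ \prod_{\nu=1}^{2N}
\chi^{(\nu)}_P(A+w_\nu).
\]
The left side of Proposition~\ref{pr:mean} equals
$\E_{\bs}\prod_i\Pi_{e_i}(\bs)$. Since $|\Pi_e|\le q^{2e}$, a set of tuples $\bs$ of
density $O(q^{-n})$ contributes $O(q^{2E-n})=O(q^E)$. So the proposition follows
from Lemma~\ref{le:all} below. We begin with a weaker bound, for primes that are
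short compared with $J$.

\begin{lemma}\label{le:small}
If $n/(5p)<e\le n/(4p)$, the proportion of $\bs\in J^{2N}$ with
$|\Pi_e(\bs)|>q^{5e/4}$ is $O(q^{-n})$.
\end{lemma}

\begin{proof}
Expanding the power and averaging over each $s_\nu$ separately gives
\begin{equation}\label{eq:moment}
\E_{\bs}|\Pi_e(\bs)|^{2m}=\sum_{(P_i,A_i)_{i\le2m}}
\Big|\E_{s\in J}\ \prod_{i\le m}\chi_{P_i}\big(A_i+(ts)^p\big)
\prod_{i>m}\overline\chi_{P_i}\big(A_i+(ts)^p\big)\Big|^{2N},
\end{equation}
where $\deg P_i=e$ and $A_i\in\cO/P_i$. Join $i\neq i'$ by an edge if $P_i=P_{i'}$
and $A_i-A_{i'}$ is a difference of two roots of $M$, possibly equal. A graph with
no isolated vertex has at most $m$ components. Such graphs therefore account for
$O(q^{2em})$ terms of \eqref{eq:moment}.

Suppose that $i$ is isolated, and put $P=P_i$. The factors involving $P$ multiply to
$\varphi((ts)^p)$, where $\varphi$ is the Frobenius function on $\cO/P$ of a product
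of translates of $\chi^{\pm1}$. This product is ramified at a finite point, because
$i$ is isolated. Since $P\nmid t$, the map $s\mapsto(ts)^p$ is an automorphism of
the additive group $\cO/P$.

The factors involving any other prime $\widetilde P$ are invariant under the
subgroup $J\cap\widetilde P\cO$. This subgroup surjects onto $\cO/P$, since
$2e\le n/(2p)$. Apply Lemma~\ref{le:vdc} with $d=1$, adding factors equal to $1$
(with subgroup $J$) until there are $2m$ subgroups. By Lemma~\ref{le:weil}, the
inner average in \eqref{eq:moment} is at most
\[
\|\varphi\|_{U^{2m}(\cO/P)}\ll q^{-e/2^{2m+1}}.
\]
Its $2N$-th power is $O(q^{-2em})$, and there are at most $q^{4em}$ terms.

Thus $\E_{\bs}|\Pi_e|^{2m}\ll q^{2em}$. By Markov's inequality the proportion in
question is $O(q^{-em/2})$, and $em/2\geq n$.
\end{proof}

Deligne's theorem now lets us pass from these degrees to all degrees.

\begin{lemma}\label{le:all}
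There is a constant $C$ such that, outside a set of $\bs\in J^{2N}$ of density
$O(q^{-n})$, we have $|\Pi_e(\bs)|\le n^Cq^e$ for all $e\geq1$.
\end{lemma}

\begin{proof}
The tuples in which every entry is repeated have density $O(|J|^{-N})=O(q^{-n})$. So
we may assume that some $s_\nu$ differs from all the other entries. Let
$V\subset\A^2$ be the set of $(T,x)$ with $x+w_i(T)\in U$ for all $i\le2N$. Let
$\cK$ be the tensor product of the pullbacks of the $\chi^{(i)}$ along these $2N$
maps $V\to U$. It is a rank one local system of finite order.

\emph{The total Betti number.} Choose a finite \'etale Galois cover
$\widetilde U\to U$ that trivializes $\chi$. Then $H^*_c(V_{\Fqbar},\cK)$ is a
summand of the compactly supported cohomology of the fiber product of the $2N$
pullbacks of $\widetilde U$ to $V$. This is an affine variety defined by $O(1)$
equations of degree $O(n)$ in $O(1)$ variables. Katz \cite{K1} proved that a
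subscheme of $\A^a$ defined by $b$ equations of degree at most $\delta$ has total
compactly supported Betti number at most $6\cdot2^b(b\delta+3)^{a+1}$. Hence
$\dim H^*_c(V_{\Fqbar},\cK)\le n^{O(1)}$.

\emph{The top degrees.} Since $t$ is nonconstant, so is $w_\nu-w_i$ for every
$i\neq\nu$. So for all but $O(n)$ values $\alpha\in\Fqbar$, no
$w_\nu(\alpha)-w_i(\alpha)$ with $i\ne\nu$ is a difference of two roots of $M$. For
such $\alpha$, the restriction of $\cK$ to the fiber $T=\alpha$ is ramified. Its
compactly supported cohomology is then concentrated in degree $1$. By the
Grothendieck--Ogg--Shafarevich formula, its dimension is at most a constant $D$.

Let $\mathrm{pr}\colon V\to\A^1$ be the projection to $T$. We have shown that
$R^2\mathrm{pr}_!\cK$ has finite support and that $R^1\mathrm{pr}_!\cK$ has generic
rank at most $D$. The Leray spectral sequence gives $H^4_c(V_{\Fqbar},\cK)=0$ and
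\[
\dim H^3_c(V_{\Fqbar},\cK)\le\dim H^2_c(\A^1_{\Fqbar},R^1\mathrm{pr}_!\cK)\le D.
\]

\emph{The trace formula.} The sum of the traces of Frobenius on $\cK$ over
$V(\F_{q^e})$ is $e\,\Pi_e(\bs)$, plus the contribution of the fibers $T=\alpha$
with $\alpha$ in a proper subfield. There are $O(q^{e/2})$ such fibers. All but
$O(n)$ of them contribute $O(q^{e/2})$ each, and the others at most $q^e$ each. By
Deligne \cite[3.3.4]{D2}, each eigenvalue of Frobenius on $H^i_c$ has absolute value
$q^{w/2}$ for an integer $w\le i$. The Grothendieck--Lefschetz formula now gives
\begin{equation}\label{eq:weights}
e\,\Pi_e(\bs)=-q^{3e/2}(\zeta_1^e+\cdots+\zeta_d^e)+O\big(n^{O(1)}q^e\big)
\qquad\text{for all }e\geq1,
\end{equation}
where $0\le d\le D$ and $|\zeta_i|=1$.

\emph{Excluding weight $3$.} Put $e_0=\lfloor n/(5p)\rfloor$. By
Lemma~\ref{le:small} we may assume that $|\Pi_e(\bs)|\le q^{5e/4}$ for
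$e_0<e\le e_0+D$. For these $e$, \eqref{eq:weights} gives
$|\sum_i\zeta_i^e|\le n^{O(1)}q^{-e_0/4}$. We claim that this forces $d=0$, which
will finish the proof.

The argument is that of Tur\'an's first main theorem \cite[Chapter 5]{Mo}. Let
$\Theta(Z)=\prod_i(1-Z/\zeta_i)$, and let $\Theta^*$ be the Taylor polynomial of
$1/\Theta$ of degree $e_0$. Then
\[
1-\Theta\Theta^*=\sum_{e_0<e\le e_0+d}c_eZ^e,\qquad
\sum_e|c_e|\le2^d\binom{e_0+d}{d}\le n^{O(1)}.
\]
This polynomial takes the value $1$ at each $\zeta_i$. Summing over $i$ gives
\[
d=\sum_ec_e\sum_i\zeta_i^e\le n^{O(1)}q^{-e_0/4}<1.\qedhere
\]
\end{proof}

\subsection{The derivative of a random polynomial}

Fix an integer $u\geq5p$. For $f'\neq0$, let $R_f$ be the product of the distinct
primes of degree at most $n/u$ that divide $f'$. Let $B_f$ be the product, with
multiplicity, of the remaining prime factors of $f'$. Call a prime \emph{medium} if
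its degree lies between $\log_qn$ and $n^{1/3}$.

\begin{definition}
A polynomial $f\in\cM_n$ is \emph{typical} if $f'\neq0$ and
\begin{enumerate}[(a)]
\item $\deg R_f\le n/(10p)$;
\item the number of medium primes dividing $R_f$ is between $\frac14\log n$ and
$\log n$;
\item no prime $P$ with $n/u<\deg P\le n/3$ divides $f'$ twice;
\item $\deg B_f\geq n/2$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{le:typical}
We have $\limsup_n\Pr(f\text{ is not typical})\le10p/u$.
\end{lemma}

\begin{proof}
If $R$ is squarefree and $\deg R\le n/2$, then $\Pr(R\mid f')=1/|R|$. So the mean of
$\deg R_f$ is at most $\sum_{\deg P\le n/u}\deg P/|P|\le n/u$, and (a) fails with
probability at most $10p/u$. The events $P\mid f'$ for medium $P$ are pairwise
independent, and their probabilities sum to $(\frac13+o(1))\log n$. By Chebyshev's
inequality, (b) fails with probability $o(1)$.

The congruences
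\begin{equation}\label{eq:deriv}
(Pw)'\equiv P'w\pmod P,\qquad(P^2w)'\equiv2PP'w\pmod{P^2}
\end{equation}
show that differentiation maps $\cO/P^3$ onto $\cO/P^2$. So
$\Pr(P^2\mid f')=|P|^{-2}$ for $\deg P\le n/3$, and (c) fails with probability
$o(1)$.

For any $\delta>0$ the sum
\[
\sum_{B\text{ monic}}|B|^{-\delta}\,|\rad B|^{-1}
=\prod_P\Big(1+\frac{1}{|P|(|P|^\delta-1)}\Big)
\]
converges. Hence at most $q^{n/30+o(n)}$ monic polynomials of degree less than $n$
have radical of degree at most $n/30$. If (a) holds and (d) fails, this leaves at
most $q^{n/30+n/2+o(n)}$ choices for $f'$. Each comes from at most $q^{n/3+1}$
polynomials $f$, and $\frac1{30}+\frac12+\frac13<1$.
\end{proof}

\begin{lemma}\label{le:inject}
A typical $f$ is determined by $B_f$ and the residues of $f$ modulo the primes
dividing $B_f$.
\end{lemma}

\begin{proof}
Let $w$ be the difference of two typical polynomials with the same data. Then
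$\deg w<n$ and $B_f\mid w'$, and each prime $P\mid B_f$ divides $w$. By
\eqref{eq:deriv}, $P^2\mid w$ for each such $P$, and $P^3\mid w$ if $P^2\mid B_f$.
If $B_f$ is squarefree, then $B_f^2\mid w$ and $w=0$ by (d). If $P^2\mid B_f$ for
some $P$, then $\deg P>n/3$ by (c), and again $w=0$.
\end{proof}

\subsection{One step for many divisors}\label{s:classes}

\begin{proof}[Proof of Proposition~\ref{pr:odd}]
Put $L=\lceil n^{1/3}\rceil$. There are at least $L$ medium primes of each possible
degree. So we can partition the medium primes into \emph{groups}, each consisting of
between $L$ and $2L$ primes of a single degree.

Consider the monic squarefree $R$ whose prime factors have degree at most $n/u$, and
which satisfy (a) and (b) in place of $R_f$. Call two of them \emph{equivalent} if
they have the same non-medium prime factors, and the same number of prime factors in
each group. Let $\cC$ be an equivalence class. Its members have a common degree $r$.
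Since $\binom Lj\geq(L/j)^j$, condition (b) gives
\begin{equation}\label{eq:classsize}
|\cC|\geq(L/\log n)^{(\log n)/4},
\end{equation}
which grows faster than any power of $n$. On the other hand, the least common
multiple of the members of $\cC$ has degree at most
$n/(10p)+2Ln^{1/3}\log n$. Let $t$ be $Q$ times this least common multiple. Then $t$
is a step, and $tJ\subset I$.

Let $\cM(\cC)$ be the set of typical $f$ with $R_f\in\cC$. It is a union of lines.
For $f\in\cM(\cC)$ put
\[
\Phi_t(f)=\Big|\E_{s\in J}\ \prod_{P\mid B_f}\chi_P\big(f+(ts)^p\big)^{v_P(f')}\Big|.
\]
Since $R_f\mid t$, the other factors of $X(f+(ts)^p)$ do not depend on $s$.
Splitting $I$ into cosets of $tJ$ therefore gives
$\Phi(f)\le\E_{s\in I}\Phi_t(f+s^p)$. By convexity,
\[
\sum_{f\in\cM(\cC)}\Phi(f)^{2N}\le\sum_{f\in\cM(\cC)}\Phi_t(f)^{2N}.
\]
Write $B_f=P_1\cdots P_j$ and $A_i=f\bmod P_i$. Then $j\le u$ and
$\sum\deg P_i\le n-r$. The quantity $\Phi_t(f)^{2N}$ is the term indexed by
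$(P_i,A_i)_i$ in Proposition~\ref{pr:mean}. By Lemma~\ref{le:inject}, distinct
$f\in\cM(\cC)$ give distinct terms, whether or not they have the same $R_f$. There
are at most $n^{u+1}$ possible sequences of degrees, so
\[
\sum_{f\in\cM(\cC)}\Phi(f)^{2N}\ \ll\ n^{(C+1)u+1}q^{n-r}
=\frac{n^{(C+1)u+1}q^n}{|\cC|}\sum_{R\in\cC}\frac1{|R|}.
\]
Now sum over the classes. The sum of $1/|R|$ over all monic $R$ of degree less than
$n$ is $n$. So by \eqref{eq:classsize}, the sum of $\Phi(f)^{2N}$ over all typical
$f$ is $o(q^n)$. H\"older's inequality and Lemma~\ref{le:typical} give
$\limsup_n\E_f\Phi(f)\le10p/u$, and $u$ was arbitrary.
\end{proof}

\section{Characteristic two}\label{s:even}

In this section $q$ is even. We write $\wp(y)=y^2+y$, and
$\psi_\kappa(y)=(-1)^{\Tr_{\kappa/\F_2}y}$ for a finite extension $\kappa/\F_q$.
For $f\in\cM_n$ we write $f'=b^2$ with $b\in\cO$.

\subsection{The sign character}

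Let $f$ be admissible, and suppose that no prime outside $S$ divides $b$ twice. For
a prime $P\notin S$ dividing $b$, let $\kappa=\cO/P$, and let $\alpha\in\kappa$ be
the class of $T$. Expand
\[
f=y+a(T-\alpha)^2+c(T-\alpha)^3+\cdots,\qquad c=b'(\alpha)^2\neq0.
\]
Replacing $f$ by $f+s^2$ replaces $(y,a,c)$ by $(y+s(\alpha)^2,\,a+s'(\alpha)^2,\,c)$.
Define
\[
\varphi_P(s)=\chi_\kappa\big(y+s(\alpha)^2\big)^2\
\psi_\kappa\Big(\frac{(a+s'(\alpha)^2)^3}{c^2}\cdot
\frac{F'}{F}\big(y+s(\alpha)^2\big)\Big),
\]
with $\varphi_P(s)=0$ if $M(y+s(\alpha)^2)=0$. The following formula takes the place
of Pellet's. It is a local form of Berlekamp's discriminant \cite{Be}.

\begin{proposition}[{\bf Local factors in characteristic 2}]\label{pr:sign}
For $f$ as above and $s\in I$,
\[
\Xi(f+s^2)=\pm\prod_{P\mid b,\ P\notin S}\varphi_P(s),
\]
with a sign that does not depend on $s$.
\end{proposition}

\begin{proof}
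Put $g=f+s^2$. Both sides vanish unless $g$ is clean, so assume that it is. The
Galois group of $\F_q(x)$ permutes the roots of $g(T)-x$. The sign of this action is
the Artin--Schreier character of some $R\in\F_q(x)$, which is well defined modulo
$\wp(\F_q(x))$.

\emph{Partial fractions.} Let $\alpha\in\Fqbar$ be a critical point of $g$, and put
$Y=x-g(\alpha)$. The sign character of the extension
$\Fqbar((T-\alpha))/\Fqbar((Y))$ is the Artin--Schreier character of a unique linear
combination $R_\alpha$ of odd negative powers of $Y$. By uniqueness,
$\sum_\alpha R_\alpha$ lies in $\F_q(x)$. The character of $R-\sum R_\alpha$ is
unramified on $\A^1$, so we may take
\[
R=R_\infty+\sum_\alpha R_\alpha,\qquad R_\infty\in\F_q[x].
\]
Each $R_\alpha$ vanishes at $\infty$, and the map
$\F_q[x]/\wp(\F_q[x])\to\F_q((1/x))/\wp(\F_q((1/x)))$ is a bijection. So the class
of $R_\infty$ is determined by the local extension at $\infty$. By
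Lemma~\ref{le:rigid}, we may take $R_\infty$ to be independent of $s$. By the same
lemma, $R_\alpha$ is independent of $s$ when $\alpha$ is a root of a prime in $S$.

\emph{The other critical points.} At any other $\alpha$, write
$Y=a\tau^2+c\tau^3+\cdots$ with $\tau=T-\alpha$, where $a$ and $c\neq0$ now denote
the coefficients for $g$. We claim that
\begin{equation}\label{eq:polar}
R_\alpha=\frac{a^3}{c^2Y}.
\end{equation}
If $a=0$, the local extension is cyclic of degree $3$, and both sides are zero. If
$a\neq0$, it has degree $2$. Let $\widetilde\tau$ be the conjugate of $\tau$, and put
$\sigma_1=\tau+\widetilde\tau$ and $\sigma_2=\tau\widetilde\tau$. The extension is
generated by $\tau/\sigma_1$, and $\wp(\tau/\sigma_1)=\sigma_2/\sigma_1^2$. Taking
the norm of $Y=a\tau^2+\cdots$ gives $Y=a\sigma_2+O(Y^2)$. Dividing
$g(\alpha+\tau)-g(\alpha+\widetilde\tau)=0$ by $\tau-\widetilde\tau$ gives
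$a\sigma_1+c\sigma_2=O(Y^2)$, since $\sigma_1$ and $\sigma_2$ are both $O(Y)$. Hence
$\sigma_2/\sigma_1^2=a^3/(c^2Y)+O(1)$, which proves \eqref{eq:polar}.

\emph{Evaluation at the roots of $F$.} Let $R^*\in\F_q(x)$ be the sum of the terms
\eqref{eq:polar}. It is regular at the roots of $M$, because $g$ is clean. Fix an
irreducible factor $\pi$ of $F$. On the decomposition group at $\pi$, the sign
character is a product of local sign characters, one for each prime $P\mid\pi(g)$.
Those with $P\in S$ do not depend on $s$. Each $P\notin S$ gives the unramified
character with Frobenius value $(-1)^{\delta_P-1}$, where $\delta_P=\deg P/\deg\pi$.
As in Proposition~\ref{pr:rootline}, $\sum\delta_P$ does not depend on $s$. Since
$R-R^*$ does not depend on $s$ either, we obtain
\[
\lambda(\pi(g))=\pm\,\psi_{\F_q}\Big(\sum_{\pi(\theta)=0}R^*(\theta)\Big)
\]
with a constant sign. Multiply over $\pi\mid F$, and use the identity
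$\sum_{F(\theta)=0}(\theta-y)^{-1}=(F'/F)(y)$, valid in characteristic $2$. The roots
$\alpha$ of a prime $P$ then contribute the second factor of $\varphi_P(s)$. The
first factor is $\chi_P(g)^{v_P(f')}$, since $v_P(f')=2$.
\end{proof}

The function $\varphi_P$ factors through $\cO/P^2$.

\begin{lemma}\label{le:u6}
If $(\chi,F)$ is nondegenerate, then
$\|\varphi_P\|_{U^6(\cO/P^2)}\ll|P|^{-1/128}$, with a constant depending only on $M$
and $\chi$.
\end{lemma}

\begin{proof}
The map $s\mapsto(s(\alpha)^2,s'(\alpha)^2)$ is an isomorphism of groups
$\cO/P^2\to\kappa^2$. After a translation, we may therefore replace $\varphi_P$ by
the function
\[
(y,a)\longmapsto\chi_\kappa(y)^2\,\psi_\kappa\big(a^3c^{-2}(F'/F)(y)\big)
\]
on $\kappa^2$. For fixed $a$, this is the Frobenius function of a character on
$U_\kappa$ with bounded Swan conductors. If $F=1$, this character is ramified by
hypothesis. If $F\neq1$, then $F'/F$ has a simple pole at a root $\theta$ of $F$. The
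characters for two distinct values of $a^3$ then have a ratio which is ramified at
$\theta$. So in both cases the character is ramified for all but at most three values
of $a$.

In the average defining the $64$th power of the norm, fix the $a$-coordinates of the
base point and of the six increments. Apply Lemma~\ref{le:weil} to the
$y$-coordinates. The average is $O(|\kappa|^{-1/2})$.
\end{proof}

\subsection{Cancellation along lines}

\begin{proof}[Proof of Theorem~\ref{th:lines} for even $q$]
If $n$ is even, $b$ is uniform among the polynomials of degree less than $n/2$. If
$n$ is odd, it is uniform among the monic polynomials of degree $(n-1)/2$. In either
case $\Pr(b\neq0\text{ and }R\mid b)\le1/|R|$ for every monic $R$, and
$\Pr(R\mid b)=1/|R|$ if $\deg R<n/2$.

Fix $0<\delta<1/3$ and an integer $E>z$, and consider the following conditions:
\begin{enumerate}[(a)]
\item no prime outside $S$ divides $b$ twice;
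\item every prime factor of $b$ has degree at most $(1-\delta)n/2$;
\item some prime $P_0\mid b$ has $E\le\deg P_0\le\delta n/8$.
\end{enumerate}
By the union bound, (a) fails with probability $O(q^{-z})+o(1)$, and (b) fails with
probability $O(\delta)+o(1)$. By Chebyshev's inequality, (c) fails with probability
$o(1)$.

Let $f$ be admissible and satisfy (a)--(c). The product of the primes dividing $b$
outside $S\cup\{P_0\}$ can be written as $B_1B_2$ with
$\deg B_i\le(1-\delta)n/2$. Indeed, if one of these primes has degree at least
$\delta n/2$, take it for $B_1$. Otherwise, put primes into $B_1$ until its degree
reaches $\delta n/2$ or none remain.

Let $H_i=I\cap B_i\cO$. This group contains $QB_iw$ for all $w$ of degree less than
$\delta n/2-k-\deg Q$, so it surjects onto $\cO/P_0^2$. Let
$w_i=\prod_{P\mid B_i}\varphi_P$. On a coset of $H_i$, the value $s(\alpha)$ is
constant for each root $\alpha$ of $B_i$. The map $s\mapsto s'(\alpha)^2$ is
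additive, and cubing is a quadratic map over $\F_2$. So on each coset of $H_i$, the
function $w_i$ is a constant times $-1$ raised to a polynomial of degree at most $2$
over $\F_2$. It follows that $\Delta_{h_1}\Delta_{h_2}w_i$ is $H_i$-invariant for
$h_1,h_2\in H_i$.

Proposition~\ref{pr:sign}, Lemma~\ref{le:vdc} with $d=3$, and Lemma~\ref{le:u6} now
give
\[
\Big|\E_{s\in I}\Xi(f+s^2)\Big|=\Big|\E_{I}\ \varphi_{P_0}w_1w_2\Big|
\le\|\varphi_{P_0}\|_{U^6(\cO/P_0^2)}\ \ll_{M,\chi}\ q^{-E/128}.
\]
So the limit superior in Theorem~\ref{th:lines} is
$O(q^{-z})+O(\delta)+O_{M,\chi}(q^{-E/128})$. Let $\delta\to0$ and $E\to\infty$.
\end{proof}

\small
\begin{thebibliography}{GWX}

\bibitem[Be]{Be} E.~R.~Berlekamp, An analog to the discriminant over fields of
characteristic two, \emph{J. Algebra} 38 (1976), 315--317.

\bibitem[Bu]{Bu} D.~A.~Burgess, On character sums and primitive roots,
\emph{Proc. London Math. Soc.} (3) 12 (1962), 179--192.

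\bibitem[Ca]{Ca} D.~Carmon, The autocorrelation of the M\"obius function and
Chowla's conjecture for the rational function field in characteristic 2,
arXiv:1409.3694.

\bibitem[CR]{CR} D.~Carmon and Z.~Rudnick, The autocorrelation of the M\"obius
function and Chowla's conjecture for the rational function field,
\emph{Q. J. Math.} 65 (2014), 53--61.

\bibitem[CEF]{CEF} T.~Church, J.~S.~Ellenberg and B.~Farb, Representation stability
in cohomology and asymptotics for families of varieties over finite fields,
\emph{Contemp. Math.} 620 (2014), 1--54.

\bibitem[CCG]{CCG} B.~Conrad, K.~Conrad and R.~Gross, Prime specialization in genus
0, \emph{Trans. Amer. Math. Soc.} 360 (2008), 2867--2908.

\bibitem[CCH]{CCH} B.~Conrad, K.~Conrad and H.~Helfgott, Root numbers and ranks in
positive characteristic, \emph{Adv. Math.} 198 (2005), 684--731.

\bibitem[D1]{D1} P.~Deligne, Les constantes des \'equations fonctionnelles des
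fonctions $L$, in \emph{Modular functions of one variable II}, Lecture Notes in
Math. 349, Springer, 1973, 501--597.

\bibitem[D2]{D2} P.~Deligne, La conjecture de Weil II,
\emph{Publ. Math. IH\'ES} 52 (1980), 137--252.

\bibitem[EVW]{EVW} J.~S.~Ellenberg, A.~Venkatesh and C.~Westerland, Homological
stability for Hurwitz spaces and the Cohen--Lenstra conjecture over function fields,
\emph{Ann. of Math.} 183 (2016), 729--786.

\bibitem[En]{En} A.~Entin, On the Bateman--Horn conjecture for polynomials over
large finite fields, \emph{Compos. Math.} 152 (2016), 2525--2544.

\bibitem[GWX]{GWX} H.~Gou, V.~Y.~Wang and M.~W.~Xu, Landau's problems through ratios
of $L$-functions, arXiv:2611.18825.

\bibitem[Go]{Go} W.~T.~Gowers, A new proof of Szemer\'edi's theorem,
\emph{Geom. Funct. Anal.} 11 (2001), 465--588.

\bibitem[GR]{GR} S.~W.~Graham and C.~J.~Ringrose, Lower bounds for least quadratic
nonresidues, in \emph{Analytic number theory}, Progr. Math. 85, Birkh\"auser, 1990,
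269--309.

\bibitem[He]{He} H.~A.~Helfgott, On the behaviour of root numbers in families of
elliptic curves, arXiv:math/0408141.

\bibitem[K1]{K1} N.~M.~Katz, Sums of Betti numbers in arbitrary characteristic,
\emph{Finite Fields Appl.} 7 (2001), 29--44.

\bibitem[K2]{K2} N.~M.~Katz, \emph{Moments, monodromy, and perversity}, Ann. of
Math. Studies 159, Princeton Univ. Press, 2005.

\bibitem[KMT]{KMT} O.~Klurman, A.~P.~Mangerel and J.~Ter\"av\"ainen, Correlations of
multiplicative functions in function fields, \emph{Mathematika} 69 (2023), 155--231.

\bibitem[La]{La} G.~Laumon, Transformation de Fourier, constantes d'\'equations
fonctionnelles et conjecture de Weil, \emph{Publ. Math. IH\'ES} 65 (1987), 131--210.

\bibitem[Mo]{Mo} H.~L.~Montgomery, \emph{Ten lectures on the interface between
analytic number theory and harmonic analysis}, CBMS 84, Amer. Math. Soc., 1994.

\bibitem[Po]{Po} B.~Poonen, Squarefree values of multivariable polynomials,
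\emph{Duke Math. J.} 118 (2003), 353--373.

\bibitem[SS1]{SS1} W.~Sawin and M.~Shusterman, On the Chowla and twin primes
conjectures over $\F_q[T]$, \emph{Ann. of Math.} 196 (2022), 457--506.

\bibitem[SS2]{SS2} W.~Sawin and M.~Shusterman, M\"obius cancellation on polynomial
sequences and the quadratic Bateman--Horn conjecture over function fields,
\emph{Invent. Math.} 229 (2022), 751--927.

\bibitem[Ta]{Ta} J.~Tate, Number theoretic background, in \emph{Automorphic forms,
representations and $L$-functions}, Proc. Sympos. Pure Math. 33, Part 2,
Amer. Math. Soc., 1979, 3--26.

\end{thebibliography}

\end{document}
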